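\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\e}{\varepsilon}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\Lip}{Lip}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{The Johnson--Lindenstrauss extension theorem\\ for $L_q$ targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46B85, 46B42, 54C20, 60J10}

\begin{abstract}
Let $2\le q<\infty$. We prove that every $L_q$-valued Lipschitz function $f$ on an $n$-point subset of an arbitrary metric space has an extension $F$ to the whole space with
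$$
\Lip(F)\lesssim \sqrt{\log n}\cdot\Lip(f),
$$
where the implied constant does not depend on $q$. The case $q=2$ is the extension theorem of Johnson and Lindenstrauss. For $q>2$ this improves the bound $\log n/\log\log n$ of Lee and Naor. It is optimal for each fixed $q$ up to a factor of order $\sqrt{\log\log n}$, and it disproves a conjecture of Naor and Rabani. The proof carries out a smoothing and approximation scheme in the target space and then takes medians; it applies to every Banach lattice of type $2$. We also show that for $q>2$ a loss of order $(\log n/\log\log n)^{\frac{q-2}{4(q-1)}}$ is unavoidable even when the domain is a Hilbert space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(\M,d)$ be a metric space and let $(Y,\|\cdot\|_Y)$ be a real Banach space. For an integer $n\ge 2$, denote by $e_n(\M,Y)$ the infimum over those $K$ with the following property: if $U\subseteq \M$ has at most $n$ points, then every $f:U\to Y$ has an extension $F:\M\to Y$ with $\Lip(F)\le K\Lip(f)$.

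The following theorem of Johnson and Lindenstrauss is the result for whose sake they proved their dimension reduction lemma.

\begin{theorem}[\cite{JL84}]\label{thm:JL}
Every metric space $\M$ satisfies $e_n(\M,\ell_2)\lesssim\sqrt{\log n}$. Moreover, for $n\ge 3$ we have $e_n(\ell_1,\ell_2)\gtrsim\sqrt{\log n/\log\log n}$.
\end{theorem}

For an arbitrary Banach space $Y$, Johnson, Lindenstrauss and Schechtman~\cite{JLS86} proved that $e_n(\M,Y)\lesssim \log n$, and Lee and Naor~\cite{LN05} improved this to $\log n/\log\log n$. Naor and Rabani~\cite[Sec.~1.3]{NR17} surveyed the case $Y=\ell_q$. For $2<q<\infty$ the bounds that they recorded are
\begin{equation}\label{eq:old}
\sqrt{\frac{\log n}{\log\log n}}\lesssim_q e_n(\ell_1,\ell_q)\lesssim \frac{\log n}{\log\log n}.
\end{equation}
The lower bound follows from Theorem~\ref{thm:JL}, because $\ell_q$ contains uniformly complemented copies of the spaces $\ell_2^k$. The upper bound makes no use of the geometry of $\ell_q$, and we know of no improvement of it in the literature.

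Naor and Rabani expected the passage from $q=2$ to $q>2$ to make extension harder. The Marcus--Pisier theorem~\cite{MP84} and Theorem~\ref{thm:JL} give $e_n(\ell_p,\ell_2)\lesssim_p(\log n)^{\frac1p-\frac12}$ for $1\le p<2$, and it is conjectured in~\cite[Sec.~1.3]{NR17} that
\begin{equation}\label{eq:NR}
\lim_{n\to\infty}\frac{e_n(\ell_p,\ell_q)}{(\log n)^{\frac1p-\frac12}}=\infty\qquad\text{whenever } 1\le p\le 2<q<\infty .
\end{equation}
Our main result is that the Johnson--Lindenstrauss bound holds for all $q\ge 2$.

\begin{theorem}\label{thm:main}
Let $2\le q<\infty$ and let $L_q=L_q(\Omega,\mu)$ for some measure space $(\Omega,\mu)$. Then for every metric space $\M$ and every integer $n\ge 2$,
\begin{equation}\label{eq:main}
e_n(\M,L_q)\lesssim\sqrt{\log n}.
\end{equation}
\end{theorem}

Throughout, $\lesssim,\gtrsim$ denote inequalities up to universal constant factors, while in $\lesssim_q,\gtrsim_q$ the factors may depend on $q$. In particular, the constant in~\eqref{eq:main} is independent of $q$. Combining Theorem~\ref{thm:main} with the first inequality in~\eqref{eq:old}, we obtain:

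\begin{corollary}\label{cor:main}
For every fixed $q\in(2,\infty)$, both $e_n(\ell_1,\ell_q)$ and $\sup_\M e_n(\M,\ell_q)$ are equal to $(\log n)^{\frac12+o(1)}$. The conjecture~\eqref{eq:NR} is false: it fails for $p=1$ and every $q\in(2,\infty)$.
\end{corollary}

Apart from the uniformity in $q$, the proof uses two features of $L_q$, namely its order structure and its Markov type. Following Ball~\cite{Bal92}, $Y$ has Markov type $p\in[1,2]$ if there is $M<\infty$ such that for every stationary reversible Markov chain $\{Z_t\}_{t\ge 0}$ on a finite set, every $Y$-valued function $g$ on that set and every $t\in\N$,
\begin{equation}\label{eq:markov type}
\E\big[\|g(Z_t)-g(Z_0)\|_Y^p\big]\le M^pt\,\E\big[\|g(Z_1)-g(Z_0)\|_Y^p\big].
\end{equation}
The least such $M$ is denoted $M_p(Y)$.

\begin{theorem}\label{thm:lattice}
Let $Y$ be a Banach lattice of Markov type $p\in[1,2]$. Then for every metric space $\M$ and every integer $n\ge 2$ we have
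$e_n(\M,Y)\lesssim M_p(Y)(\log n)^{1/p}$.
\end{theorem}

A Banach lattice of Rademacher type $2$ has an equivalent norm whose modulus of smoothness is of power type $2$ (see~\cite[Sec.~1.f]{LT79}), so it has Markov type $2$ by~\cite{NPSS06}. Hence $e_n(\M,Y)=O(\sqrt{\log n})$ for every such lattice, for example for $Y=L_q(L_r)$ with $2\le q,r<\infty$.

\medskip
\noindent{\bf Notation for measures and lattices.} Logarithms are natural. For probability measures $\nu,\tilde\nu$ on a finite set $V$, the entropy and the relative entropy are
$$
H(\nu)\eqdef\sum_{w\in V}\nu(w)\log\frac{1}{\nu(w)},\qquad D(\nu\,\|\,\tilde\nu)\eqdef\sum_{w\in V}\nu(w)\log\frac{\nu(w)}{\tilde\nu(w)}\in[0,\infty].
$$
Recall that $D$ is jointly convex and lower semicontinuous. The lattice operations are denoted $\vee,\wedge,|\cdot|$. By Kakutani's theorem (see~\cite[Sec.~1.b]{LT79}), the ideal generated by finitely many elements of a Banach lattice is lattice isomorphic to a space of continuous functions on a compact set. We may therefore verify inequalities between such elements pointwise.

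\subsection{The smoothing and approximation scheme}\label{sec:scheme}

Our scheme resembles, and takes its name and two-part form from, the method that Giladi, Mendel and Naor~\cite{GMN11} formulated for metric cotype inequalities. They replace a function on a discrete torus by its averages against suitable probability measures, and they ask two things of these measures: the averages should stay close to the function, and they should vary slowly. The final estimate comes from balancing these two demands.

In our setting there is no group to convolve on, and the domain $\M$ has no structure at all. We therefore average on the image $V=f(U)$, which is a finite subset of the target, and we let the averaging measure depend on the point.

Let $(V,d_V)$ be a finite metric space, and fix $r\ge 1$ and $A,S,L>0$. We call two families $\{\nu_v\}_{v\in V}$ and $\{\tilde\nu_v\}_{v\in V}$ of probability measures on $V$ an {\em $(r,A,S)$-smoothing and approximation scheme at scale $L$} if they have the following two properties.

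\medskip
\noindent{\em (A) Approximation property:} for every $v\in V$,
\begin{equation}\label{eq:A}
\sum_{w\in V}\tilde\nu_v(w)\,d_V(w,v)^r\le (AL)^r.
\end{equation}

\noindent{\em (S) Smoothing property:} for every $u,v\in V$ with $d_V(u,v)\le L$,
\begin{equation}\label{eq:S}
D(\nu_u\,\|\,\tilde\nu_v)\le S.
\end{equation}

When the smoothing inequality of~\cite{GMN11} is tested on point masses, as in the lower bounds of that paper, it bounds the total variation distance between nearby translates of the kernels. Condition~\eqref{eq:S} is an entropic version of such a bound. It remains useful when $S$ is large, and this is what will make~\eqref{eq:main} uniform in $q$.

The following proposition explains why these schemes are relevant to extension.

\begin{proposition}\label{prop:scheme}
Suppose that either $Y$ is a Banach lattice and $r=1$, or $Y=L_q$ and $r=q$. Let $U\subseteq \M$ be finite and let $f:U\to Y$ be $1$-Lipschitz. Assume that $A\ge 1$, and that for every $L>0$ the set $V=f(U)$, with the metric of $Y$, admits an $(r,A,S)$-smoothing and approximation scheme at scale $L$. Then $f$ has an extension $F:\M\to Y$ with
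\begin{equation}\label{eq:scheme bound}
\Lip(F)\lesssim Ae^{2S/r}.
\end{equation}
\end{proposition}

Here is the idea. Real-valued Lipschitz functions extend without loss~\cite{McS34}, so it is tempting to extend $f$ one coordinate at a time. Consider a point $x\in\M$ at distance about $L$ from $U$. The slope that a coordinate needs near $x$ is governed by its oscillation on the part of $U$ that lies within distance about $L$ of $x$. So we need to bound the norm of the coordinatewise oscillation, whereas the Lipschitz condition bounds only the norm of each separate difference. Since different coordinates may oscillate on different pairs of points, in $L_q$ these two quantities can differ by a power of $n$.

To repair this, we replace each $u\in V$ by the coordinatewise median of $\nu_u$. By~\eqref{eq:S}, a set that carries half of the mass of $\nu_u$ cannot be negligible for $\tilde\nu_v$. Consequently the medians of {\em all} the neighbors $u$ of $v$ lie in a single order interval around $v$, and~\eqref{eq:A} bounds the size of this interval. After this replacement the coordinatewise approach works.

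It remains to find good schemes. We will show that, at every scale, an $n$-point subset of $L_q$ has a $(q,A,S)$-scheme with $A\lesssim\sqrt{q+\log n}$ and $S\lesssim q$. By duality it suffices to satisfy~\eqref{eq:A} and~\eqref{eq:S} on average with respect to given weights, and for this we run the random walk that the weights define. In $T$ steps the walk moves a distance of order at most $\sqrt{qT}L$. Its entropy is at most $\log n$, so a typical step contributes at most $(\log n)/T$ to it. We then take $T$ to be about $(\log n)/q$.

\subsection{A lower bound for Hilbertian domains}The failure of~\eqref{eq:NR} at $p=1$ should be contrasted with its validity near $p=2$. As recorded in~\cite{NR17}, it follows from~\cite{Nao01,LN05} that $e_n(\ell_2,\ell_q)\gtrsim_q(\log n/\log\log n)^{(q-2)/q^2}$. Our second result improves this exponent for every $q>2$.

\begin{theorem}\label{thm:lower}
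For every $q\in(2,\infty)$ and every integer $n\ge 3$,
$$
e_n(\ell_2,\ell_q)\gtrsim_q\left(\frac{\log n}{\log\log n}\right)^{\frac{q-2}{4(q-1)}}.
$$
\end{theorem}

As $q\to\infty$ the new exponent tends to $\frac14$, while the previous one tends to $0$. By Dvoretzky's theorem, the same bound holds when $\ell_2$ is replaced by any infinite dimensional Banach space. It follows that the limit in~\eqref{eq:NR} is indeed infinite when $\frac43<p\le 2$ and $q>\frac{4(p-1)}{3p-4}$. In~\cite{NR17} this was verified for $p>\frac32$ and a range of $q$ that is bounded unless $p=2$.

\subsection{The relation to earlier work and some open problems}

The proof of Theorem~\ref{thm:JL} in~\cite{JL84} reduces the dimension of the target and returns to the original space by Kirszbraun's theorem. Neither step is used here, so we obtain a different proof also for $q=2$. Ball's extension theorem~\cite{Bal92} uses the Markov type of the domain; in Theorem~\ref{thm:lattice} it is the Markov type of the target that matters.

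Several of our ingredients are known. The passage from uniform estimates to reversible Markov chains by duality is Ball's~\cite{Bal92}. The identity for entropy increments in Lemma~\ref{lem:entropy} is classical in the theory of random walks; see~\cite{KV83,BDKY15}. Lemma~\ref{lem:displacement} is the forward--backward martingale argument of~\cite{LZ88,NPSS06}. Gluing according to the distance from $U$ is Whitney's method, as used in~\cite{JLS86,LN05}.

Krauthgamer, Petruschka and Sapir~\cite{KPS25} and Naor and Ren~\cite{NRen25} constructed random partitions of $n$-point subsets of $L_q$ with separation parameter $O_q(\sqrt{\log n})$. These are closely related to our schemes. In~\cite{NRen25} they are used to extend functions whose {\em domain} is a finite subset of $L_q$.

Nonlinear averaging in the target is also behind recent progress on $L_1$. Cheng, Wang and Xiang~\cite{CWX26} used it to prove a sharp metric cotype inequality. Ball's extension problem for $L_1$ was solved by Naor~\cite{Nao26}, who deduced the existence of cut sparsifiers of quality $O(\sqrt{\log n})$. A solution for $\ell_1$ in~\cite{OAI26} uses the expected median of three endpoints of a random walk. Our use of medians is different: we need them in order to control the coordinatewise oscillation over all neighbors simultaneously.

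We end the introduction with what our arguments leave open.

\begin{ques}
What is the exact order of $\sup_\M e_n(\M,\ell_q)$ for fixed $q>2$? A factor of $\sqrt{\log\log n}$ separates~\eqref{eq:main} from the lower bound in~\eqref{eq:old}.
\end{ques}

\begin{ques}
For which $p\in(1,2]$ and $q>2$ is the limit in~\eqref{eq:NR} infinite? Is the exponent in Theorem~\ref{thm:lower} sharp?
\end{ques}

\begin{ques}
Does the bound $O(\sqrt{\log n})$ hold for every Banach lattice of finite cotype, or for the Schatten classes $S_q$ with $2<q<\infty$? Our extension need not take values in the linear span of $f(U)$, so we do not know it for general subspaces of $L_q$ either.
\end{ques}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:lattice}}\label{sec:proof}

The schemes that we need are supplied by the following two lemmas, both of which are proved in Section~\ref{sec:key}.

\begin{lemma}\label{lem:key}
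Let $(V,d_V)$ be a metric space with at most $n$ points, where $n\ge 2$. Fix $r\ge 1$, $T\in\N$ and $B,L>0$. Suppose that every stationary reversible Markov chain $\{Z_t\}_{t\ge 0}$ on $V$ with $d_V(Z_1,Z_0)\le L$ almost surely satisfies
\begin{equation}\label{eq:key assumption}
\forall\, t\in\{1,\ldots,T\},\qquad \E\big[d_V(Z_t,Z_0)^r\big]\le (BL)^r.
\end{equation}
Then $V$ admits an $\big(r,3B,\frac{3\log n}{T}\big)$-smoothing and approximation scheme at scale $L$.
\end{lemma}

\begin{lemma}\label{lem:displacement}
Let $2\le q<\infty$ and let $\{Z_t\}_{t\ge 0}$ be a stationary reversible Markov chain on a finite subset of $L_q$. Then for every $t\in\N$,
$$
\E\big[\|Z_t-Z_0\|_q^q\big]\le \big(3\sqrt{qt}\big)^q\,\E\big[\|Z_1-Z_0\|_q^q\big].
$$
\end{lemma}

We first prove Proposition~\ref{prop:scheme}, and then deduce the two theorems.

\subsection{Medians}

Let $V$ be a finite subset of a Banach lattice $Y$, and let $\Gamma,L>0$. A {\em $\Gamma$-envelope of $V$ at scale $L$} is a pair of mappings $m,E:V\to Y$ such that for all $u,v\in V$,
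\begin{equation}\label{eq:envelope}
\|u-v\|_Y\le L\implies |m(u)-v|\le E(v),\qquad\text{and}\qquad \|E(v)\|_Y\le \Gamma L.
\end{equation}
Taking $u=v$ shows that $E(v)\ge 0$.

\begin{lemma}\label{lem:median}
Let $Y$ and $r$ be as in Proposition~\ref{prop:scheme}. If a finite set $V\subseteq Y$ admits an $(r,A,S)$-smoothing and approximation scheme at scale $L$, then it has a $\Gamma$-envelope at scale $L$ with $\Gamma=(4e^{2S})^{1/r}A$.
\end{lemma}

\begin{proof}
For $u,v\in V$ define
$$
m(u)\eqdef\bigvee_{\substack{W\subseteq V\\ \nu_u(W)\ge \frac12}}\ \bigwedge_{w\in W}w,\qquad E(v)\eqdef\bigg(4e^{2S}\sum_{w\in V}\tilde\nu_v(w)|w-v|^r\bigg)^{\frac1r}.
$$
The bound $\|E(v)\|_Y\le\Gamma L$ follows from~\eqref{eq:A}, by the triangle inequality when $r=1$ and by integration when $Y=L_q$ and $r=q$.

Fix $u,v\in V$ with $\|u-v\|_Y\le L$. We claim that for every $W\subseteq V$,
\begin{equation}\label{eq:not negligible}
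\nu_u(W)\ge\frac12\implies\tilde\nu_v(W)\ge\frac{1}{4e^{2S}}.
\end{equation}
Indeed, by~\eqref{eq:S} and the log-sum inequality,
$$
S\ge \nu_u(W)\log\frac{\nu_u(W)}{\tilde\nu_v(W)}+\nu_u(V\setminus W)\log\frac{\nu_u(V\setminus W)}{\tilde\nu_v(V\setminus W)}\ge\frac12\log\frac{1}{\tilde\nu_v(W)}-\log 2,
$$
where we used that the entropy of a measure on two points is at most $\log 2$.

Now regard the elements of $V$ as functions, fix a point $\omega$, and write $\tau=m(u)(\omega)$. The set $W_+=\{w\in V:\ w(\omega)\ge\tau\}$ contains a set $W$ at which the maximum defining $\tau$ is attained, so $\nu_u(W_+)\ge\frac12$. The set $\{w\in V:\ w(\omega)>\tau\}$ has $\nu_u$-measure less than $\frac12$, since otherwise it would take part in that maximum and give a value larger than $\tau$. So $W_-=\{w\in V:\ w(\omega)\le\tau\}$ also satisfies $\nu_u(W_-)\ge\frac12$.

Take $W=W_+$ if $\tau\ge v(\omega)$, and $W=W_-$ otherwise. Every $w\in W$ then satisfies $|w(\omega)-v(\omega)|\ge|\tau-v(\omega)|$. Hence by~\eqref{eq:not negligible},
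$$
\sum_{w\in V}\tilde\nu_v(w)|w(\omega)-v(\omega)|^r\ge\frac{|\tau-v(\omega)|^r}{4e^{2S}}.
$$
This is the required inequality $|m(u)-v|\le E(v)$ at $\omega$.
\end{proof}

\subsection{From envelopes to extensions}

\begin{lemma}\label{lem:extension}
Let $Y$ be a Banach lattice, let $U\subseteq\M$ be finite and nonempty, and let $f:U\to Y$ be $1$-Lipschitz. Suppose that $\Gamma\ge 1$ and that $f(U)$ has a $\Gamma$-envelope at every scale. Then $f$ has an extension $F:\M\to Y$ with $\Lip(F)\le 80\Gamma$.
\end{lemma}

\begin{proof}
For $x\in\M$ write $\delta(x)=d(x,U)$, and choose $c(x)\in U$ with $d(x,c(x))=\delta(x)$.

We start with a single scale. Fix $j\in\Z$, write $\ell=2^j$ and $\M_j=\{x\in\M:\ \delta(x)\le\ell\}$, and let $(m,E)$ be a $\Gamma$-envelope of $f(U)$ at scale $4\ell$. For $x\in\M_j$ and $t\ge\ell$ define
\begin{equation}\label{eq:def Fj}
h(x,t)\eqdef\bigvee_{\substack{a\in U\\ d(x,a)\le t}}m(f(a)),\qquad F_j(x)\eqdef\frac1\ell\int_\ell^{2\ell}h(x,t)\,dt.
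\end{equation}
The supremum is over a nonempty finite set, and $h(x,\cdot)$ is a step function.

Write $E_x=E(f(c(x)))$, so that $\|E_x\|_Y\le4\Gamma\ell$. If $a\in U$ and $d(x,a)\le3\ell$, then $\|f(a)-f(c(x))\|_Y\le d(a,c(x))\le4\ell$. Hence~\eqref{eq:envelope} implies that
\begin{equation}\label{eq:order interval}
\forall\, t\in[\ell,3\ell],\qquad f(c(x))-E_x\le h(x,t)\le f(c(x))+E_x.
\end{equation}
In particular,
\begin{equation}\label{eq:Fj approx}
\forall\, x\in\M_j,\qquad \|F_j(x)-f(c(x))\|_Y\le4\Gamma2^j.
\end{equation}

Suppose that $x,y\in\M_j$ and $\e=d(x,y)\le\ell$. The ball of radius $t$ around $y$ is contained in the ball of radius $t+\e$ around $x$, so $h(y,t)\le h(x,t+\e)$. Therefore
\begin{multline*}
F_j(y)-F_j(x)\le\frac1\ell\int_\ell^{2\ell}\big(h(x,t+\e)-h(x,t)\big)\,dt\\
=\frac1\ell\int_0^\e\big(h(x,2\ell+s)-h(x,\ell+s)\big)\,ds\stackrel{\eqref{eq:order interval}}{\le}\frac{2\e}{\ell}E_x.
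\end{multline*}
Exchanging $x$ and $y$, we conclude that $|F_j(x)-F_j(y)|\le\frac{2\e}{\ell}(E_x+E_y)$. Thus
\begin{equation}\label{eq:Fj smooth}
x,y\in\M_j\ \text{ and }\ d(x,y)\le2^j\implies\|F_j(x)-F_j(y)\|_Y\le16\Gamma d(x,y).
\end{equation}

We now glue the scales. Let $\phi_j:(0,\infty)\to[0,1]$ vanish outside $(2^{j-2},2^j)$, equal $1$ at $2^{j-1}$, and be affine on each of the intervals $[2^{j-2},2^{j-1}]$ and $[2^{j-1},2^j]$. Then $\phi_j$ is $2^{2-j}$-Lipschitz, $\sum_{j\in\Z}\phi_j=1$, and at each point at most two of these functions are nonzero. Set $F=f$ on $U$, and for $x\in\M\setminus U$ define
$$
F(x)\eqdef\sum_{j\in\Z}\phi_j(\delta(x))F_j(x),
$$
where the terms with vanishing coefficient are omitted. If $\phi_j(\delta(x))\ne0$ then $\delta(x)<2^j<4\delta(x)$. So $F$ is well defined, and by~\eqref{eq:Fj approx},
\begin{equation}\label{eq:F approx}
\forall\, x\in\M,\qquad\|F(x)-f(c(x))\|_Y\le16\Gamma\delta(x).
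\end{equation}

Take $x,y\in\M$ with $\delta(y)\le\delta(x)$, and write $\e=d(x,y)$. If $\e\ge\delta(x)$ then $d(c(x),c(y))\le3\e$, and~\eqref{eq:F approx} gives $\|F(x)-F(y)\|_Y\le32\Gamma\e+3\e\le35\Gamma\e$.

If $\e<\delta(x)$ then $\delta(y)>0$, and since the functions $\phi_j$ sum to $1$,
\begin{multline}\label{eq:two sums}
F(x)-F(y)=\sum_{j\in\Z}\phi_j(\delta(x))\big(F_j(x)-F_j(y)\big)\\
+\sum_{j\in\Z}\big(\phi_j(\delta(x))-\phi_j(\delta(y))\big)\big(F_j(y)-f(c(y))\big).
\end{multline}
Whenever $\phi_j(\delta(x))\ne0$ we have $x,y\in\M_j$ and $\e<2^j$. So by~\eqref{eq:Fj smooth} the first sum in~\eqref{eq:two sums} has norm at most $16\Gamma\e$. The second sum has at most four nonzero coefficients, and for each of them $y\in\M_j$. By~\eqref{eq:Fj approx}, each of the corresponding terms has norm at most $2^{2-j}\e\cdot4\Gamma2^j=16\Gamma\e$. Altogether, $\|F(x)-F(y)\|_Y\le80\Gamma\e$.
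\end{proof}

Proposition~\ref{prop:scheme} follows by combining Lemma~\ref{lem:median} and Lemma~\ref{lem:extension}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $U\subseteq\M$ have at most $n$ points, let $f:U\to L_q$ be $1$-Lipschitz, and write $V=f(U)$.

Suppose first that $q\le\log n$. Set $T=\lceil(\log n)/q\rceil$, so that $\log n\le qT\le2\log n$. By Lemma~\ref{lem:displacement}, for every $L>0$ the assumption~\eqref{eq:key assumption} holds with $r=q$ and $B=3\sqrt{qT}$. Lemma~\ref{lem:key} therefore provides, at every scale, a $(q,A,S)$-smoothing and approximation scheme with $A=9\sqrt{2\log n}$ and $S=3q$. By Proposition~\ref{prop:scheme}, $f$ has an extension $F$ with $\Lip(F)\lesssim Ae^{6}\lesssim\sqrt{\log n}$.

If $q>\log n$ then no smoothing is needed. Given $L>0$, take $m(u)=u$, and let $E(v)$ be the supremum of $|u-v|$ over those $u\in V$ with $\|u-v\|_q\le L$. Then $\|E(v)\|_q\le n^{1/q}L\le eL$, so Lemma~\ref{lem:extension} applies with $\Gamma=e$.
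\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Again let $f:U\to Y$ be $1$-Lipschitz with $|U|\le n$, and set $T=\lceil\log n\rceil$. By~\eqref{eq:markov type} and Jensen's inequality, $V=f(U)$ satisfies~\eqref{eq:key assumption} for every $L>0$, with $r=1$ and $B=M_p(Y)T^{1/p}$. By Lemma~\ref{lem:key} it has a $(1,3B,3)$-smoothing and approximation scheme at every scale. Proposition~\ref{prop:scheme} completes the proof.
\end{proof}

\section{Proof of Lemma~\ref{lem:key} and Lemma~\ref{lem:displacement}}\label{sec:key}

Sections~\ref{sec:displacement} and~\ref{sec:entropy} show that a reversible random walk has the approximation and smoothing properties on average. In Section~\ref{sec:duality} we remove the averages.

\subsection{Displacement of reversible chains}\label{sec:displacement}

We use the following inequality (see~\cite{Rio09}). If $q\ge2$ and $\eta_1,\ldots,\eta_t$ is a sequence of real martingale differences, then
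\begin{equation}\label{eq:martingale}
\Big(\E\Big[\Big|\sum_{s=1}^t\eta_s\Big|^q\Big]\Big)^{\frac2q}\le(q-1)\sum_{s=1}^t\big(\E[|\eta_s|^q]\big)^{\frac2q}.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:displacement}]
Both sides of the desired inequality are integrals over $\Omega$. It therefore suffices to show that every real-valued function $g$ on the state space satisfies
\begin{equation}\label{eq:scalar}
\big(\E[|g(Z_t)-g(Z_0)|^q]\big)^{\frac1q}\le3\sqrt{qt}\,\kappa,\qquad\text{where }\ \kappa\eqdef\big(\E[|g(Z_1)-g(Z_0)|^q]\big)^{\frac1q}.
\end{equation}
Let $b(v)=\E[g(Z_1)-g(Z_0)\,|\,Z_0=v]$. By Jensen's inequality and stationarity, $b(Z_s)$ has $L_q$ norm at most $\kappa$ for every $s$. For $s\in\{1,\ldots,t\}$ put
$$
\eta_s=g(Z_s)-g(Z_{s-1})-b(Z_{s-1}),\qquad\eta_s'=g(Z_{s-1})-g(Z_s)-b(Z_s).
$$
Then $\eta_1,\ldots,\eta_t$ is a martingale difference sequence, and by reversibility so is $\eta_t',\ldots,\eta_1'$. Each of these variables has $L_q$ norm at most $2\kappa$. Moreover,
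$$
2\big(g(Z_t)-g(Z_0)\big)=\sum_{s=1}^t\eta_s-\sum_{s=1}^t\eta_s'+b(Z_0)-b(Z_t).
$$
By~\eqref{eq:martingale}, the right hand side has $L_q$ norm at most $4\sqrt{(q-1)t}\,\kappa+2\kappa\le6\sqrt{qt}\,\kappa$. This proves~\eqref{eq:scalar}.
\end{proof}

\subsection{Entropy increments}\label{sec:entropy}

Let $\rho$ be a symmetric probability measure on $V\times V$ whose marginal $\pi(v)=\sum_{u\in V}\rho(v,u)$ is everywhere positive. The transition matrix $P(v,u)=\rho(v,u)/\pi(v)$ is reversible with respect to $\pi$. Write $P^t_v$ for the distribution after $t$ steps of the chain that starts at $v$. For $T\in\N$ define
\begin{equation}\label{eq:def nu}
\nu_u\eqdef\frac1T\sum_{t=1}^{T}P_u^{t-1},\qquad\tilde\nu_v\eqdef\frac1T\sum_{t=1}^TP_v^t.
\end{equation}

\begin{lemma}\label{lem:entropy}
If $|V|\le n$ then the measures~\eqref{eq:def nu} satisfy
$$
\sum_{u,v\in V}\rho(u,v)D(\nu_u\,\|\,\tilde\nu_v)\le\frac{\log n}{T},
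$$
where the terms with $\rho(u,v)=0$ are omitted.
\end{lemma}

\begin{proof}
Write $H_t=\sum_{v\in V}\pi(v)H(P_v^t)$, so that $H_0=0$ and $H_T\le\log n$. Since $\rho(u,v)=\pi(v)P(v,u)$ and $\sum_{u\in V}P(v,u)P_u^{t-1}=P_v^t$, for every $t\in\N$ we have
\begin{multline*}
\sum_{u,v\in V}\rho(u,v)D\big(P_u^{t-1}\,\|\,P_v^t\big)\\
=-\sum_{u\in V}\pi(u)H(P_u^{t-1})+\sum_{v\in V}\pi(v)\sum_{w\in V}\Big(\sum_{u\in V}P(v,u)P_u^{t-1}(w)\Big)\log\frac1{P_v^t(w)}=H_t-H_{t-1}.
\end{multline*}
By the joint convexity of $D$, the sum in the statement of the lemma is therefore at most $\frac1T\sum_{t=1}^T(H_t-H_{t-1})=H_T/T$.
\end{proof}

\subsection{Duality}\label{sec:duality}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\mathscr N=\{(u,v)\in V\times V:\ d_V(u,v)\le L\}$. Given families $\nu=\{\nu_v\}_{v\in V}$ and $\tilde\nu=\{\tilde\nu_v\}_{v\in V}$ of probability measures on $V$, define for $v\in V$ and $(u,v)\in\mathscr N$,
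$$
a_v(\nu,\tilde\nu)\eqdef\frac{1}{(BL)^r}\sum_{w\in V}\tilde\nu_v(w)d_V(w,v)^r,\qquad s_{u,v}(\nu,\tilde\nu)\eqdef\frac{T}{\log n}D(\nu_u\,\|\,\tilde\nu_v).
$$
It suffices to find $(\nu,\tilde\nu)$ for which all of these numbers are at most $3$.

Let $\mathscr C$ be the set of those $z\in\R^V\times\R^{\mathscr N}$ for which there exists $(\nu,\tilde\nu)$ with $z_v\ge a_v(\nu,\tilde\nu)$ for all $v\in V$ and $z_{u,v}\ge s_{u,v}(\nu,\tilde\nu)$ for all $(u,v)\in\mathscr N$. The functions $a_v,s_{u,v}$ are nonnegative, convex and lower semicontinuous on a compact convex set, and they are finite when all the measures are uniform. Hence $\mathscr C$ is a nonempty closed convex subset of the nonnegative orthant. It is also stable under increasing coordinates.

Suppose for contradiction that $(3,\ldots,3)\notin\mathscr C$. By the separation theorem there are weights $\{\alpha_v\}_{v\in V}$ and $\{\beta_{u,v}\}_{(u,v)\in\mathscr N}$, necessarily nonnegative, which we normalize to have total sum $1$, such that
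\begin{equation}\label{eq:separation}
\inf_{z\in\mathscr C}\bigg(\sum_{v\in V}\alpha_vz_v+\sum_{(u,v)\in\mathscr N}\beta_{u,v}z_{u,v}\bigg)>3.
\end{equation}
Since $\mathscr C$ lies in the nonnegative orthant, \eqref{eq:separation} persists if we add a small positive number to all the weights and renormalize. So we may assume that all the weights are positive.

Define a symmetric probability measure $\rho$ on $V\times V$, with support $\mathscr N$, by
$$
\forall\,(u,v)\in\mathscr N,\qquad\rho(u,v)\eqdef\frac{\beta_{u,v}+\beta_{v,u}}2+\alpha_v\mathbf 1_{\{u=v\}}.
$$
Then $\beta_{u,v}\le2\rho(u,v)$, and the marginal $\pi$ of $\rho$ satisfies $\alpha_v\le\pi(v)$. Let $\{Z_t\}_{t\ge0}$ be the associated stationary reversible chain, whose steps have length at most $L$, and let $(\nu,\tilde\nu)$ be given by~\eqref{eq:def nu}. By~\eqref{eq:key assumption},
$$
\sum_{v\in V}\alpha_va_v(\nu,\tilde\nu)\le\sum_{v\in V}\pi(v)a_v(\nu,\tilde\nu)=\frac1T\sum_{t=1}^T\frac{\E[d_V(Z_t,Z_0)^r]}{(BL)^r}\le1.
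$$
By Lemma~\ref{lem:entropy},
$$
\sum_{(u,v)\in\mathscr N}\beta_{u,v}s_{u,v}(\nu,\tilde\nu)\le2\sum_{(u,v)\in\mathscr N}\rho(u,v)s_{u,v}(\nu,\tilde\nu)\le2.
$$
In particular all the numbers $s_{u,v}(\nu,\tilde\nu)$ are finite. We have thus found a point of $\mathscr C$ that violates~\eqref{eq:separation}.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. As in~\cite{Nao01} and in the lower bounds of~\cite{GMN11}, the coordinates of our example are scalar functions of linear functionals. The gain over the exponent $(q-2)/q^2$ comes from using many more functionals than the dimension of the domain.

Fix $q\in(2,\infty)$, and let $k$ be an integer that is sufficiently large in terms of $q$. Write
\begin{equation}\label{eq:parameters}
L\eqdef k^{\frac{q}{4(q-1)}},\qquad a\eqdef L^{1-\frac2q}=\frac{\sqrt k}{L}=k^{\frac{q-2}{4(q-1)}},\qquad N\eqdef\lceil L^q\rceil.
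\end{equation}

\subsection{A system of linear functionals}

\begin{lemma}\label{lem:frame}
There exist $\xi_1,\ldots,\xi_N\in\R^k$ with $\frac12\le\|\xi_i\|_2\le2$ such that for all $z\in\R^k$,
\begin{equation}\label{eq:frame}
\sum_{i=1}^N\min\{1,|\langle\xi_i,z\rangle|\}^q\lesssim_q\|z\|_2^2+\frac{N}{k^{q/2}}\|z\|_2^q.
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi_i=g_i/\sqrt k$, where $g_1,\ldots,g_N$ are independent standard Gaussian vectors in $\R^k$. Since $N$ is polynomial in $k$, the bounds on $\|\xi_i\|_2$ hold for all $i$ with probability that tends to $1$ as $k\to\infty$.

The operator norm of an $s\times k$ standard Gaussian matrix exceeds $\sqrt k+\sqrt s+t$ with probability at most $e^{-t^2/2}$; see~\cite[Thm.~II.13]{DS01}. Apply this with $t=2\sqrt{s\log(eN/s)}$ to each of the at most $(eN/s)^s$ matrices that are formed by $s$ of the vectors $g_i$, for every $s\in\{1,\ldots,N\}$. The total probability of failure is at most $\sum_{s=1}^\infty e^{-s}<\frac35$. We may therefore fix an outcome for which all of the above bounds hold.

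Given $z\in\R^k$, let $x_1\ge\cdots\ge x_N$ be the decreasing rearrangement of $\{|\langle\xi_i,z\rangle|\}_{i=1}^N$. Then for every $s$,
$$
x_s\le\bigg(\frac1s\sum_{i=1}^sx_i^2\bigg)^{\frac12}\le\frac{\|z\|_2}{\sqrt s}+3\|z\|_2\sqrt{\frac{\log(eN/s)}{k}}.
$$
As $q>2$, we have $\sum_{s=1}^\infty\min\{1,\|z\|_2/\sqrt s\}^q\lesssim_q\|z\|_2^2$. Also $\sum_{s=1}^N(\log(eN/s))^{q/2}\lesssim_qN$. These two estimates imply~\eqref{eq:frame}.
\end{proof}

\subsection{A periodic mapping: Proof of Theorem~\ref{thm:lower}}

Define $\Phi:\R^k\to\ell_q^N$ by
$$
\Phi(z)\eqdef a\big(\sin\langle\xi_1,z\rangle,\ldots,\sin\langle\xi_N,z\rangle\big).
$$
By Lemma~\ref{lem:frame} and~\eqref{eq:parameters}, for all $z,z'\in\R^k$,
\begin{equation}\label{eq:coarse lip}
\|\Phi(z)-\Phi(z')\|_q\lesssim_qL^{1-\frac2q}\|z-z'\|_2^{\frac2q}+\frac{aN^{1/q}}{\sqrt k}\|z-z'\|_2\lesssim L+\|z-z'\|_2.
\end{equation}
Let $U$ be a maximal $L$-separated subset of the Euclidean ball of radius $2\sqrt k$ centered at the origin. By comparing volumes, $|U|\le(1+4\sqrt k/L)^k\le k^k$. By~\eqref{eq:coarse lip}, the restriction $f$ of $\Phi$ to $U$ satisfies $\Lip(f)\lesssim_q1$.

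Suppose that $F:\ell_2^k\to\ell_q$ is a $K$-Lipschitz extension of $f$. After projecting onto the first $N$ coordinates, we may assume that $F$ takes values in $\ell_q^N$. Write $R=F-\Phi$. Since $R$ vanishes on $U$, it follows from~\eqref{eq:coarse lip} that for every $z\in\R^k$,
$$
\|R(z)\|_q\lesssim_q(K+1)\big(L+d(z,U)\big)\lesssim(K+1)\Big(L+\max\big\{0,\|z\|_2-2\sqrt k\big\}\Big).
$$
Let $G$ be a standard Gaussian vector in $\R^k$. By the concentration of $\|G\|_2$, and since $L\ge1$,
\begin{equation}\label{eq:error}
\frac1N\sum_{i=1}^N\E\big[|R_i(G)|^q\big]\lesssim_q\frac{(K+1)^qL^q}{N}\le(K+1)^q.
\end{equation}
Fix an index $i$ for which $\E[|R_i(G)|^q]$ is at most the average in~\eqref{eq:error}.

The vector $h=\pi\xi_i/\|\xi_i\|_2^2$ satisfies $\|h\|_2\le2\pi$ and $\Phi_i(z+h)=-\Phi_i(z)$. Hence for every $z\in\R^k$,
\begin{equation}\label{eq:half period}
2a|\sin\langle\xi_i,z\rangle|=|\Phi_i(z+h)-\Phi_i(z)|\le2\pi K+|R_i(z)|+|R_i(z+h)|.
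\end{equation}
The variance of $\langle\xi_i,G\rangle$ lies in $[\frac14,4]$, so $\E[|\sin\langle\xi_i,G\rangle|]\gtrsim1$. By a change of variable and the Cauchy--Schwarz inequality,
$$
\E\big[|R_i(G+h)|\big]=\E\Big[|R_i(G)|e^{\langle h,G\rangle-\frac12\|h\|_2^2}\Big]\le e^{\frac12\|h\|_2^2}\big(\E[R_i(G)^2]\big)^{\frac12}\lesssim_qK+1.
$$
Substituting $z=G$ in~\eqref{eq:half period} and taking expectations, we conclude that $a\lesssim_qK+1$.

Since $e_n(\ell_2,\ell_q)\ge1$, we have shown that $e_n(\ell_2,\ell_q)\gtrsim_qk^{\frac{q-2}{4(q-1)}}$ whenever $n\ge k^k$ and $k$ is sufficiently large in terms of $q$. The largest $k$ with $k^k\le n$ is of order $\log n/\log\log n$. The remaining bounded range of $n$ is absorbed into the implied constant. \qed

\end{document}
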